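# Finiteness for the groups of homeomorphisms of simply-connected 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homeomorphism group of a compact simply-connected topological 4-manifold has finitely generated homotopy groups, provided that the boundary is empty, or is connected and fixed pointwise. We prove the same for the group $\mathrm{Top}(4)$ of homeomorphisms of $\mathbb R^4$. This answers two questions of Konno and extends Kupers's finiteness theorem for $\mathrm{Top}(n)$ to $n=4$. As an application, the inclusion $\mathrm{Diff}(X,\partial)\hookrightarrow\mathrm{Homeo}(X,\partial)$ has finitely generated image on every higher homotopy group, although its source can be infinitely generated. The main step is a version of Freedman's disk theorem for families: in a $d$-parameter family of immersed disks with an algebraic dual, the number of double points can be reduced to a bound depending only on $d$.

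## 1. Introduction

The aim of this paper is to bound the size of the homeomorphism group of a simply-connected 4-manifold in every degree. As an application, we show that the inclusion
$$\mathrm{Diff}(X,\partial)\hookrightarrow \mathrm{Homeo}(X,\partial)$$
retains only a finitely generated quotient of each higher homotopy group. Here both groups consist of maps fixing $\partial X$ pointwise.

We begin with some background. Gauge theory shows that this inclusion is not a weak homotopy equivalence for many closed $X$, by Baraglia [Ba21], and for many $X$ with boundary, by Konno and Taniguchi [KT]. Building on Watanabe's work [Wa], Lin and Xie [LX] extended this to all compact orientable $X$. The smooth side is now known to be very large. Its Torelli groups [Ru], mapping class groups [Ba26, Ko], higher homotopy groups [Ba23, AR] and the homology of its classifying spaces [Ko] can all be infinitely generated. See [Ko26] for a survey.

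Much less is known about the topological side. The group $\pi_0(\mathrm{Homeo}(X,\partial))$ is computed in [Fr, Pe, Qu, GGHKP, OP], and $\pi_k(\mathrm{Top}(4))$ is known for $k\le4$ [FQ, 8.7]. Lin, Xie and Zhang [LXZ] recently determined the fundamental groups of spaces of topological arcs. In higher degrees there are lower bounds [LX, GR23]. Kupers [Ku] proved that $\mathrm{Top}(n)$ has finitely generated homotopy groups for $n\ne4,5,7$, but his proof uses smoothing theory and embedding calculus in high dimensions. Konno [Ko, Section 5] asked whether the homology groups of $B\mathrm{Homeo}(X)$ are finitely generated for closed simply-connected $X$. He asked the same for the space $\mathcal M^{fs}(X)$ which classifies $X$-bundles with a vector bundle structure on the vertical tangent microbundle.

Our main theorems are the following.

**Theorem 1.1.** *Let $X$ be a compact simply-connected topological 4-manifold whose boundary is empty or connected. Then $\pi_k(\mathrm{Homeo}(X,\partial))$ is finitely generated for every $k$.*

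**Theorem 1.2.** *The group $\pi_k(\mathrm{Top}(4))$ is finitely generated for every $k$.*

Theorem 1.1 involves no stabilization and no condition on the intersection form, and $X$ need not be smoothable. We say that a space is *of finite type* if it is weakly equivalent to a CW complex with finitely many cells in each dimension. The next statement answers both of Konno's questions.

**Corollary 1.3.** *For $X$ as in Theorem 1.1, the space $B\mathrm{Homeo}(X,\partial)$ is of finite type. So are $B\mathrm{Top}(4)$ and, for $X$ closed and smooth, $\mathcal M^{fs}(X)$. In particular their homology groups are finitely generated.*

**Corollary 1.4.** *Let $X$ be as in Theorem 1.1 and smooth, and let $k\ge1$. Then the maps*
$$\pi_k(\mathrm{Diff}(X,\partial))\to\pi_k(\mathrm{Homeo}(X,\partial)),\qquad H_k(B\mathrm{Diff}(X,\partial))\to H_k(B\mathrm{Homeo}(X,\partial))$$
*have finitely generated images. Hence if the source is infinitely generated, or has infinite rank, then the same holds for the kernel.*

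**Corollary 1.5.** *The Pontryagin classes $p_1,p_2,\dots$ are algebraically independent in $H^*(B\mathrm{Top}(4);\mathbb Q)$.*

*Remark 1.6.* Some hypothesis on $\pi_1(X)$ is needed, since $\pi_0(\mathrm{Homeo}(S^1\times D^3,\partial))$ is infinitely generated [BG]. Our results are qualitative, and we do not compute the groups.

The two theorems are proved together by induction on the degree, by carrying out Casson's construction [Ca] in families. Up to a finitely generated obstruction, a bundle with fiber $X$ contains a family of immersed disks. Theorem 3.1 bounds the number of their double points, so only finitely many kinds of singular disks are needed. The non-generic ones occur in positive codimension and are controlled by the induction. Thus the bundle can essentially be trivialized along one immersed disk. After finitely many repetitions the trivialized region contains an embedded disk, by Freedman's theorem. This leads to $D^4$, where the Alexander trick applies.

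Several ideas are borrowed. The filling argument in Subsection 2.2 resembles that of Aharoni and Haxell [AH], and its nilpotence step is modeled on Milnor's link groups [Mi]. We stratify a discriminant in the manner of Vassiliev [Va]. Deducing finiteness for $\mathrm{Top}(n)$ from the work of Galatius and Randal-Williams is Kupers's strategy [Ku]. Lin and Xie [LX] used that work to realize a characteristic class of $\mathrm{Top}(4)$ on a bundle of 4-manifolds.

The paper is organized as follows. Section 2 recalls known results and introduces a complex of disks and a space of immersed disks. Section 3 proves Theorems 1.1 and 1.2, and Section 4 proves the corollaries. Two technical proofs are given in the appendix.

## 2. Preliminaries

We call a topological 4-manifold *admissible* if it is compact, oriented and simply-connected, with non-empty connected boundary. A *2-handlebody* is $D^4$ with 2-handles attached. For admissible $X$, put $\mathcal M(X)=B\mathrm{Homeo}(X,\partial)$. Let $G_X$ be the identity component of $\mathrm{Homeo}(X,\partial)$, so that $BG_X$ is the universal cover of $\mathcal M(X)$. When convenient we require homeomorphisms to fix a collar, which changes no homotopy types. A codimension-zero embedding $Z\subset X$ induces a map $\mathcal M(Z)\to\mathcal M(X)$. Homotopy quotients are written $S/\!/G$.

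A homomorphism of abelian groups is *almost injective* if its kernel is finitely generated, *almost onto* if its cokernel is, and an *almost isomorphism* if both are. We use the five lemma and the Hurewicz theorem modulo finitely generated groups. A fibration with base and fibers of finite type has total space of finite type.

### 2.1. Topological 4-manifolds

Submanifolds are locally flat. We freely use smoothings of open 4-manifolds, normal bundles and transversality [FQ, 8.2, 9.3, 9.5], as well as local contractibility and parametrized isotopy extension [EK, Si]. A finger move changes the fundamental group of the complement of a surface by killing a commutator $[m,gm'g^{-1}]$ of meridians, and $g$ can be prescribed [Ca].

**Theorem 2.1** ([Fr, Theorem 1.1], [FQ, 5.1B], [PRT]).

1. *A Casson handle is homeomorphic to $D^2\times\mathbb R^2$ relative to its attaching region.*
2. *Let $Z$ be a simply-connected 4-manifold and $\gamma\subset\partial Z$ a framed knot. Let $c\in H_2(Z,\gamma)$ and $s\in H_2(Z)$ satisfy $\partial c=[\gamma]$, $c\cdot c=s\cdot s=0$ and $s\cdot c=1$. Then $c$ is represented by an embedded disk with simply-connected complement.*

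**Theorem 2.2** ([Fr, Bo]). *Let $Z_1,Z_2$ be admissible, with the same boundary $Y$ and the same Kirby–Siebenmann invariant. Suppose that some isometry of their intersection forms induces the identity on the kernel $H_2(Y)$ and on the cokernel $H_1(Y)$. In the spin case, suppose also that they induce the same spin structure on $Y$. Then $Z_1\cong Z_2$ relative to $Y$. If $Y=S^3$, every isometry is realized by such a homeomorphism.*

It follows that a given $Y$ has only finitely many admissible fillings with a given form $\lambda$, up to homeomorphism relative to $Y$. Indeed, isometries of $\lambda$ induce all automorphisms of $\operatorname{coker}\lambda$ modulo torsion. So they have finitely many orbits on the isomorphisms $\operatorname{coker}\lambda\cong H_1(Y)$, and these determine $\ker\lambda\cong H_2(Y)$ by duality. We also recall that a contractible admissible manifold embeds in $D^4$, since its double is $S^4$.

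Identify $H_2(X,\partial X)$ with $H_2(X)^*$. The *variation* of $h\in\mathrm{Homeo}(X,\partial)$ is the map $\Delta_h:H_2(X)^*\to H_2(X)$ given by $[x]\mapsto[x-hx]$.

**Theorem 2.3** ([OP, Theorem A]). *For admissible $X$ with form $\lambda$, the variation identifies $\pi_0(\mathrm{Homeo}(X,\partial))$ with the group*
$$\mathcal V(X)=\{\Delta\mid\Delta+\Delta^t=\Delta\lambda\Delta^t\},\qquad \Delta_1*\Delta_2=\Delta_1+(1-\Delta_1\lambda)\Delta_2 .$$

The inverse of $\Delta$ is $\Delta^t$. The representation $\Delta\mapsto\left(\begin{smallmatrix}1-\Delta\lambda&\Delta\\0&1\end{smallmatrix}\right)$ shows that $\mathcal V(X)$ is arithmetic. An embedding $i:Z\to X$ induces $\Delta\mapsto i_*\Delta i_*^t$, so the kernel of $\mathcal V(Z)\to\mathcal V(X)$ is also arithmetic. Arithmetic groups have classifying spaces of finite type [BS].

**Theorem 2.4** ([Le, La]). *Let $M,Q$ be smoothable 4-manifolds without boundary. Let $A\subset M$ be closed, and suppose that no component of $M\setminus A$ has compact closure. Fix the germ along $A$ of a topological immersion into $Q$. Then the differential is a weak equivalence from the space of topological immersions $M\to Q$ with this germ to the corresponding space of maps of tangent microbundles.*

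The following selection lemma is of a well-known kind; compare [Us]. We prove it in the appendix.

**Lemma 2.5.** *Let $K$ be a compact polyhedron of dimension at most $d$, and $P$ a simplicial complex. For $b\in K$ let $P_b\subset P$ be a $(d-1)$-connected subcomplex or open subset. Suppose that $\{b\mid L\subset P_b\}$ is open for every compact polyhedron $L\subset P$. Then there is a continuous map $s:K\to P$ with $s(b)\in P_b$ for all $b$.*

For subcomplexes, let $s_v$ be the barycentric coordinates of $s$ and put $t_v=\max(0,\,2s_v/\max_ws_w-1)$. We obtain finitely many functions $t_v:K\to[0,1]$ such that, for all $b$,
$$\max_vt_v(b)=1\quad\text{and}\quad\{v\mid b\in\operatorname{supp}t_v\}\text{ is a simplex of }P_b. \tag{2.1}$$

### 2.2. A complex of disks

Let $Z$ be admissible. Consider a framed link in $\partial Z$ whose components are divided into classes, called *colors*. Suppose that for each component $\gamma$ we are given a class $s_\gamma\in H_2(Z)$ and a set $C_\gamma\subset H_2(Z,\gamma)$ of classes with boundary $[\gamma]$, such that:

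- (a) $s_\gamma\cdot s_\gamma=0$, and every $c\in C_{\gamma'}$ satisfies $c\cdot c=0$ and $s_\gamma\cdot c=\delta_{\gamma\gamma'}$.
- (b) Given one class in $C_{\gamma'}$ for each $\gamma'$ in a possibly empty set of components other than $\gamma$, some element of $C_\gamma$ is orthogonal to all of them.

Define a simplicial complex $\mathcal D$ as follows. A vertex is a system of disjoint disks bounded by the components of one color, with classes in the sets $C_\gamma$ and with simply-connected complement. Vertices span a simplex if they are disjoint and their union has simply-connected complement. We allow a system to occur as a vertex several times, with different labels.

**Proposition 2.6.** *If there are at least $n(d)=5^d+d$ colors, then $\mathcal D$ is $(d-1)$-connected.*

*Proof.* Let $k\le d$, and let $\phi:\partial I^k\to\mathcal D$ be a map into the $(k-1)$-skeleton. Subdivide $I^k$ by a cubical grid so fine that the barycentric coordinates of $\phi$ vary by less than $1/2k$ on each cube. By cubes we mean cubes of all dimensions.

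For a cube $\sigma\subset\partial I^k$, let $\tau(\sigma)$ be the set of vertices whose coordinate is at least $1/2k$ on all of $\phi(\sigma)$. This is a non-empty simplex with at most $k$ vertices. For the other cubes put $\tau(\sigma)=\emptyset$. Then $\rho\subset\sigma$ implies $\tau(\rho)\supset\tau(\sigma)$.

Fewer than $5^k$ other cubes lie in a common cube with a given one. So we can assign to each $\sigma$ a color not used in $\tau(\sigma)$, in such a way that distinct faces of a cube receive distinct colors. We shall construct vertices $u_\sigma$ of these colors such that:

1. $u_\sigma$ is disjoint from $\tau(\sigma)$, and from $u_\rho$ for all $\rho\subsetneq\sigma$;
2. the complement of $\tau(\sigma)\cup\bigcup_{\rho\subseteq\sigma}u_\rho$ is simply-connected.

This suffices. The $u_\sigma$ define a simplicial map from the barycentric subdivision of $I^k$ to $\mathcal D$. Choose $v_\sigma\in\tau(\sigma)$ for each boundary cube. The map defined by the $v_\sigma$ is linearly homotopic to $\phi$. For a chain $\sigma_0\subset\dots\subset\sigma_p$ in the boundary, the sets $\{u_{\sigma_0},\dots,u_{\sigma_i},v_{\sigma_i},\dots,v_{\sigma_p}\}$ are simplices. They give a homotopy between the two maps on $\partial I^k$.

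We construct the $u_\sigma$ in order of increasing dimension and keep them in general position with each other. During the construction they are bounded by distinct parallel copies of the link components. At the end we move their boundaries back, near $\partial Z$ and away from all other colors.

Suppose that $\sigma$ is the next cube. Put
$$Y=Z\setminus\Big(\tau(\sigma)\cup\bigcup_{\rho\subsetneq\sigma}u_\rho\Big).$$
The group $\pi_1(Y)$ is finitely generated. It is perfect by (a), because the colors involved are distinct. Let $N_\rho$ be the normal closure of the meridians of $u_\rho$. Let $\Gamma$ be the quotient of $\pi_1(Y)$ by all $[N_\rho,N_{\rho'}]$ with $\rho,\rho'$ incomparable. We claim that $\Gamma=1$.

Work in $\Gamma$. For a chain $\alpha$ of proper faces of $\sigma$, put $N_\alpha=\bigcap_{\rho\in\alpha}N_\rho$, with $N_\emptyset=\Gamma$. The complement of $\tau(\sigma)\cup\bigcup_{\rho\in\alpha}u_\rho$ is simply-connected. For non-empty $\alpha$ this follows from (2) for its largest element. Hence $\Gamma=\prod_{\rho\notin\alpha}N_\rho$, and
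$$[N_\alpha,\Gamma]=\prod_{\rho\notin\alpha}[N_\alpha,N_\rho]\subset\prod_{\substack{\rho\notin\alpha\\ \alpha\cup\{\rho\}\text{ a chain}}}N_{\alpha\cup\{\rho\}} .$$
Chains have bounded length, so $\Gamma$ is nilpotent. Since it is perfect, it is trivial.

Therefore finitely many finger moves between incomparable $u_\rho$ and $u_{\rho'}$ make $Y$ simply-connected. Choose the guiding arcs with endpoints near the boundaries of these disks. Choose them disjoint from all other disks present, including those of every $\tau(\sigma')$. Each move is then an isotopy of one $u_\rho$ which preserves (1). It also preserves (2) for every cube already treated, because it changes the relevant union either by an isotopy or by a finger move.

Let $\gamma$ have the color of $\sigma$. By (a) and (b), the class $s_\gamma$ and some $c\in C_\gamma$ are orthogonal to all the disks removed from $Z$. So they lift to $Y$, and Theorem 2.1(2) gives a disk in $Y$ with simply-connected complement. Do this for each component of the color in turn, and perturb into general position. The result is $u_\sigma$. ∎

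### 2.3. The space of immersed disks

Let $D$ be the unit disk, put $H=D\times\mathbb R^2$, and identify $D$ with $D\times0$. A *handle* in an admissible manifold $X$ is an embedding $e:H\to X$ with $e^{-1}(\partial X)=\partial H$. Fix a handle such that $X\setminus e(D)$ is simply-connected. Let $\gamma=e(\partial D)$, and let $\mu\subset\partial X$ be a meridian of $\gamma$. Intersection with $e(D)$ defines a surjection $\delta:H_2(X)\to\mathbb Z$.

An *immersed disk* is a germ along $D$ of a local homeomorphism $F:H\to X$ with two properties:

- $F=e$ near $\partial D$.
- Whenever $x,y\in D$ and $F(x)=F(y)$, the *transition* $\tau_{yx}:(H,x)\to(H,y)$ defined by $F\tau_{yx}=F$ is smooth.

A family over a compact polyhedron $K$ is a germ along $K\times D$ of a fiber-preserving local homeomorphism $K\times H\to K\times X$. It must equal $e$ near $K\times\partial D$, and its transitions must be smooth and vary continuously in the $C^\infty$-topology. No smooth structure on $X$ is used.

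Families over simplices form a simplicial set, and $\mathcal W$ denotes the component of $e$. The group $G_X$ acts on it. The appendix gives a metrizable model, to which the words "open" and "closed" refer. We write $f=F|_D$.

The points of $D$ which share their image with another point are the *marked points*. For $x\ne y$ with $f(x)=f(y)$, the *multiplicity* of $\{x,y\}$ is the dimension of the local algebra of $\mathrm{pr}_{\mathbb R^2}\circ\tau_{yx}|_D$ at $x$. It equals $1$ exactly when the two sheets are transverse. The *complexity* $c(F)\le\infty$ is the sum of all multiplicities.

Under a small perturbation, a pair splits into pairs whose total multiplicity is no larger; see [AGV, §5]. Thus $c$ is upper semicontinuous. If $c(F)<\infty$, each pair has a local intersection number, bounded in absolute value by its multiplicity. These numbers sum to zero, since $F$ is framed and homotopic to $e$.

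Call $F$ *good* if $\mu$ is null-homotopic in $X\setminus f(D)$. This is an open condition. Put
$$\mathcal W_N=\{F\in\mathcal W\mid F\text{ is good and }c(F)\le2N\}.$$

**Lemma 2.7.** *Let $h_1^{b,t},\dots,h_r^{b,t}:D\to\mathbb R^2$, for $(b,t)\in K\times[0,1]$, be a continuous family of maps which vanish at $0$ and take distinct values at each $x\ne0$. Then there is a continuous family of homeomorphisms $\Phi^{b,t}$ of $D\times\mathbb R^2$ over $D$, with $\Phi^{b,0}=\mathrm{id}$, carrying the graph of each $h_i^{b,0}$ to that of $h_i^{b,t}$.*

*Proof.* Put $\rho(x)=|x|+\max_{i,b,t}|h_i^{b,t}(x)|$. For $x\ne0$, apply isotopy extension to the configurations $(h_i^{b,t}(x))_i$ in the disk of radius $\rho(x)$, continuously in $(b,x)$. Since $\rho(x)\to0$ as $x\to0$, the result extends by the identity over $x=0$. ∎

Suppose that $c(F)<\infty$. In suitable coordinates, the sheets through a multiple point are graphs of functions $h_i$ as above. Apply the lemma to the homotopy which replaces $h_i(x)$ by $\frac{|x|}{t}h_i(tx/|x|)$ on $|x|\le t$. This shows that $f(D)$ is locally the cone on a link. Hence $f(D)$ has a compact mapping cylinder neighborhood $T$, whose exterior we denote by $Z_F$.

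The boundary of $Z_F$ is connected, and $\pi_1(Z_F)$ is normally generated by $\mu$. The exact sequence of $(X,Z_F)$ gives $H_1(Z_F)=0$ and
$$0\to\mathbb Z^{b_1(f(D))}\to H_2(Z_F)\to\ker\delta\to0. \tag{2.2}$$
In particular, $F$ is good if and only if $Z_F$ is admissible.

We now stratify $\mathcal W_N$. The *record* of $F$ consists of its marked points, their partition according to their images, and the $2N$-jets of the transitions. These jets determine the multiplicities. For each of the finitely many patterns of partitions and multiplicities, the possible records form a semialgebraic set. Divide it into finitely many semialgebraic manifolds $R$ by repeatedly removing the top-dimensional smooth part. The preimage $S\subset\mathcal W_N$ of such an $R$ is a *stratum*. Strata are $G_X$-invariant.

Order the strata by increasing complexity, then by decreasing number of marked points, then by order of removal. If a small perturbation preserves the complexity, then every pair persists. If it also preserves the number of marked points, then it preserves the pattern and the record changes continuously. Hence every initial union of strata is open.

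The path components of the strata with only transverse double points are called *chambers*. Those of the strata which have, in addition, exactly one double point of multiplicity two are called *walls*. The chambers and walls form an open set $\mathcal W_N^1$. Near a wall the normal form is $(x,y)\mapsto(x,y^2-t)$. So crossing a wall from its *lower* side, the side with fewer double points, is a finger move.

**Proposition 2.8.** *Each stratum $S$ has a codimension $q$. It is $0$ for chambers, $1$ for walls, and at least $2$ otherwise. If $S$ is closed in an invariant open set $\mathcal O$, there is a Thom isomorphism*
$$H_j(\mathcal O,\mathcal O\setminus S)\cong H_{j-q}(S;\mathbb Z^w),$$
*where $\mathbb Z^w$ is a local system of rank one. The same holds for homotopy quotients by $G_X$, and for invariant open subsets of $S$.*

The proof is in the appendix.

**Proposition 2.9.** *Let $S$ be a stratum. Along a path in $S$ the image $f(D)$ moves by an ambient isotopy. Each homotopy fiber of $S/\!/G_X\to R$ has finitely many components. Each of these is the covering space of some $\mathcal M(Z_F)$ with fundamental group $\ker(\mathcal V(Z_F)\to\mathcal V(X))$. Consequently $S/\!/G_X$ fibers over a space $B_S$ of finite type, with fibers $BG_{Z_F}$.*

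*Proof.* Let $\hat R$ be the simplicial set of marked points and transition germs whose jets lie in $R$. The map $\hat R\to R$ is an equivalence, by linear interpolation of germs with the same jet.

We show that $S\to\hat R$ is a fibration. Let $F_b$ be a family, and consider a homotopy of its marked points and transitions. By precomposing with diffeomorphisms of $D$, we may assume that the marked points do not move. At a multiple point with preimages $x_1,\dots,x_r$, let $\tau_i^{b,t}:(H,x_i)\to(H,x_1)$ be the prescribed germs. After subdividing the parameters, the sheets $\tau_i^{b,t}(D)$ are graphs over a common disk. Their multiplicities are constant, so over a smaller disk they meet only at the origin. With $\Phi^{b,t}$ as in Lemma 2.7, the germs
$$\psi_i^{b,t}=(\tau_i^{b,0})^{-1}(\Phi^{b,t})^{-1}\tau_i^{b,t}$$
form an isotopy of the germ of the pair $(H,D)$ at $x_i$. Extend them to an isotopy $\psi^{b,t}$ of $(H,D)$ supported near the marked points [Si]. Then $F_b\psi^{b,t}$ has the prescribed transitions and the same image $f_b(D)$. This is the required lift.

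A point of $\hat R$ determines a germ of a 4-manifold by gluing $H$ to itself, and hence an abstract neighborhood $T$. The fiber over this point is equivalent to a union of components of the space of embeddings $T\to X$ which are standard near $\gamma$. Isotopy extension and Theorem 2.3 now give the first assertion and the description of the components.

It remains to see that only finitely many isotopy classes of embeddings of $T$ occur. By (2.2), their exteriors all have the same intersection form. So they fall into finitely many homeomorphism classes relative to the boundary.

Suppose that $\psi_1,\psi_2$ have exteriors $Z_1,Z_2$ in the same class. Then $h\psi_1=\psi_2$ for some $h\in\mathrm{Homeo}(X,\partial)$. The two disks are homotopic relative to $\gamma$, so $\Delta_h$ and $\Delta_h^t=\Delta_{h^{-1}}$ both vanish on $\delta$. Hence $\Delta_h\in\ker\delta\otimes\ker\delta$. Any splitting of (2.2) preserves the forms, so it lifts $\Delta_h$ to an element of $\mathcal V(Z_1)$. By Theorem 2.3 we can correct $h$ by a homeomorphism of $Z_1$ so that $h\in G_X$. Thus $\psi_1$ and $\psi_2$ are isotopic.

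Finally, let $B_S$ be the fiberwise Postnikov 1-truncation of $S/\!/G_X\to R$. The base $R$ is semialgebraic, and the fibers are finite unions of classifying spaces of arithmetic groups. So $B_S$ is of finite type. ∎

## 3. Proof of the main theorems

### 3.1. Bounding the number of double points

**Theorem 3.1.** *For every $d$ there is a number $N(d)$, independent of $X$ and $e$, such that $\mathcal W_N\hookrightarrow\mathcal W$ is $d$-connected for all $N\ge N(d)$.*

We first describe the moves. In $\mathbb R^4$ with coordinates $(x,y,z,w)$, put
$$P_1=\{y=1-x^2,\ w=0\},\quad P_2=\{y=z=0\},\quad \Theta=\{0\le y\le1-x^2,\ z=w=0\}.$$
A *Whitney chart* for $F$ is a topological embedding $\omega$ of a neighborhood of $\Theta$ into $X$ with two properties. The set $\omega^{-1}f(D)$ consists of the two sheets $P_1$ and $P_2$, and $F^{-1}\omega$ is a smooth embedding near each sheet. The *core* of the chart is $\omega(\Theta)$. A *finger chart* is defined in the same way from two disjoint planes and a segment joining them.

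The usual Whitney or finger move pushes one sheet by a smooth isotopy of the model, supported as close to the core as we wish. The new transitions are smooth, so the move is a path in $\mathcal W$. During a Whitney move, two double points merge into one of multiplicity two and disappear.

A chart for one member of a family extends to all nearby members. One extends it near $f_b(D)$ using the smooth structure there, and then applies isotopy extension.

*Proof of Theorem 3.1.* Let $F_b$, $b\in I^k$, be a family with $k\le d$ and with $F_b\in\mathcal W_N$ for $b\in\partial I^k$. We deform it into $\mathcal W_N$, keeping the boundary in $\mathcal W_N$.

**Step 1: general position.** Call a transverse double point *visible* if neither of its preimages has the same first coordinate as another marked point. The *defect* of $F$ is $c(F)$ minus the number of visible double points. It is upper semicontinuous. We claim that an arbitrarily small perturbation makes the defect less than a constant $c_0=c_0(d)$ everywhere.

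The defect is bounded in terms of $l$ and $d$ unless one of the following occurs:

- a pair has multiplicity at least $l$;
- a point has more than $d+2$ preimages;
- more than $d$ multiple points fail to be transverse double points;
- the first coordinates of the marked points satisfy more than $d$ independent equalities.

Each event is witnessed by the jets at a bounded number $r$ of distinct points, through a condition of codimension greater than $2r+d$. For the first event we take $l$ large and use Tougeron's theorem that this codimension tends to infinity with $l$ [To].

Put $\phi_v=\mathrm{id}+\chi v$, where $v$ ranges over a small ball $B$ of polynomial maps $\mathbb R^4\to\mathbb R^4$ of high degree. Here $\chi$ vanishes near $\partial H$ and equals $1$ near all marked points. These perturbations realize all variations of the jets in question. So for each $b$, the closed set of those $v$ for which $F_b\phi_v$ has defect at least $c_0$ is covered by countably many smooth images of manifolds of dimension less than $\dim B-d$. Its complement is $(d-1)$-connected, and Lemma 2.5 proves the claim.

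Put $n=n(d)$ and $N(d)=c_0+2n\cdot5^d$.

**Step 2: making the disks good.** Each $\pi_1(Z_{F_b})$ is finitely generated, perfect, and normally generated by $\mu$. So finitely many finger moves make $F_b$ good.

Form a complex $P$ as follows. A vertex is a family of finite systems of finger charts with disjoint cores, defined over an open set of parameters, whose moves make $F_b$ good throughout that set. Vertices span a simplex of $P_b$ if they are defined at $b$ and their cores at $b$ are disjoint. New arcs can always be chosen disjoint from finitely many given arcs. Hence every finite subcomplex of $P_b$ lies in a cone, and $P_b$ is contractible.

Take functions $t_v$ as in (2.1), and perform the moves of $v$ up to time $t_v(b)$. By compactness, the supports can be taken thin enough to be disjoint. At every $b$, at least one system of moves is completed. The other moves preserve goodness, because deleting their supports from the exterior deletes neighborhoods of arcs, which does not change $\pi_1$.

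Near $\partial I^k$ the family was already good, so there we cut the times off to zero. Now repeat Step 1. All $F_b$ are good and have defect less than $c_0$.

**Step 3: Whitney circles.** Let $c$ be the maximum complexity in the family, and suppose that $c>2N$. It is attained on a compact set $K_0$ in the interior of $I^k$. The local intersection numbers sum to zero. So at each point of $K_0$ there are more than $N-c_0\ge2n\cdot5^d$ visible double points of each sign.

Take a fine cubical grid, and let $K$ be the union of the $k$-cubes meeting $K_0$. For a cube $\sigma$ of $K$, let $\mathrm{St}(\sigma)$ be the union of the cubes of $K$ containing it. This set is contractible. If the grid is fine enough, then at least $2n\cdot5^d$ double points of each sign persist and stay visible over $\mathrm{St}(\sigma)$.

From these choose a set $B_\sigma$ of $n$ disjoint triples, each consisting of a positive, a negative and a spare double point. By the count above, we may choose these sets one after another so that distinct faces of any cube $\rho$ have disjoint sets over $\mathrm{St}(\rho)$.

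Fix a circle concentric with $\partial D$ which encloses all marked points. Let $\Gamma_\sigma\subset D$ be the tree formed by its lower half and the vertical segments joining this half to the preimages of the points of $B_\tau$, for $\tau\subseteq\sigma$. Define $\Gamma'_\sigma$ in the same way using only $\tau\subsetneq\sigma$. By visibility, these trees contain no other marked points. Over $\mathrm{St}(\sigma)$ they are carried to each other by a family of diffeomorphisms of $D$.

For each triple of $B_\sigma$, choose two disjoint arcs joining the preimages of its positive point to those of its negative point. Choose all these arcs disjoint, with interiors missing the marked points, in a thin neighborhood of $\Gamma_\sigma$ and away from $\Gamma'_\sigma$. This is possible because the complement of $\Gamma'_\sigma$ in that neighborhood is connected. Transport the arcs over $\mathrm{St}(\sigma)$ by the diffeomorphisms.

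We treat the cubes in order of decreasing dimension. If $\sigma\subsetneq\rho$, then the arcs of $\rho$ avoid $\Gamma'_\rho\supset\Gamma_\sigma$. So the arcs of $\sigma$ can be taken disjoint from them over $\mathrm{St}(\rho)$.

Each pair of arcs maps to a Whitney circle. Its two double points have opposite signs. Hence we can choose a *collar* for it, that is, the germ along $\partial\Theta$ of a Whitney chart, continuously over $\mathrm{St}(\sigma)$.

Extend the collar to an immersed disk in $X$. Let $t$ be its relative Euler number, and $p$ the intersection number of its interior with $f_b(D)$. A boundary twist [FQ, 1.3] changes both $t$ and $p$ by $\pm1$. Pushing one arc across a preimage of the spare double point changes only $p$, by $\pm1$, and can be done keeping the arcs disjoint. So we may choose the arcs and collars with $t$ and $p$ even. This holds throughout $\mathrm{St}(\sigma)$ once it holds at one parameter.

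Declare the circles of $\sigma$ *active* on the open star of its barycenter in the barycentric subdivision of $K$. The cubes active at any $b\in K$ form a non-empty chain. So at every $b\in K$ there are at least $n$ active circles, and they are disjoint.

**Step 4: Whitney disks.** Fix $b\in K$. The active collars meet $\partial Z_{F_b}$ in a framed link, and we give each component its own color. For a component $\beta$, let $s_\beta$ be the class of the Clifford torus at its positive double point. Let $C_\beta$ be the set of all classes with boundary $[\beta]$ and square zero.

The tori lie in $\partial Z_{F_b}$ and are dual to the link components. So condition (a) of Subsection 2.2 holds, and the $s_\beta$ are mutually orthogonal.

To check (b), start with the disk of Step 3. Adding an even multiple of a class dual to $\delta$ makes $p=0$. This gives a class in $H_2(Z_{F_b},\beta)$ of even square. Adding a multiple of $s_\beta$ makes the square zero. Adding multiples of the other tori then makes it orthogonal to any given classes of other colors.

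Form a new complex $P$. A vertex is a family of Whitney charts extending one of the collars, defined over an open set on which that collar is active. Vertices span a simplex of $P_b$ if they are defined at $b$, their cores are disjoint, and the union of $f_b(D)$ with these cores has simply-connected complement. The last condition says that finitely many meridians are null-homotopic, so it is open in $b$.

Finitely many vertices of $P_b$ give vertices of the complex $\mathcal D$ of $Z_{F_b}$, once the neighborhood of $f_b(D)$ is taken thin enough. Conversely, every vertex of $\mathcal D$ thickens to a Whitney chart, since its relative Euler number is zero, and this chart extends to nearby parameters. By Proposition 2.6, $P_b$ is $(d-1)$-connected.

Take functions $t_v$ as in (2.1). Multiply them by a function which equals $1$ on $K_0$ and is supported in the interior of $K$. Perform the Whitney move of $v$ up to time $t_v(b)$. By compactness, we can take the supports so thin that they are disjoint and that $\mu$ is null-homotopic away from them and from $f_b(D)$.

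The disks therefore remain good. The complexity increases nowhere and drops on $K_0$. After repeating Step 1, we have a family of good disks with smaller maximum complexity. Induction on $c$ completes the proof. ∎

Let $D_N\subset e(H)$ be obtained from $e(D)$ by adding $N$ positive and $N$ negative local kinks, or equivalently by $N$ trivial finger moves. Let $X_N$ be its exterior. A chamber is *standard* if its disks have images isotopic to some $D_j$.

**Lemma 3.2.** *Every chamber becomes standard after sufficiently many pairs of kinks are added. If the lower side of a wall is standard, with image $D_j$, then so is its upper side, and the exteriors in the wall are homeomorphic to $X_j\natural(S^2\times D^2)$.*

*Proof.* The complement of a good disk is simply-connected, so every finger arc is isotopic to a trivial one. Thus crossing a wall adds or removes a pair of kinks, up to isotopy. The exterior on the wall is the lower exterior with a trivial arc drilled out, which gives the second assertion.

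For large $N$, the space $\mathcal W_N$ is connected by Theorem 3.1. By Proposition 2.8, every chamber is then joined to that of $e$ by finitely many wall crossings. This gives the first assertion. ∎

### 3.2. The inductive step for homeomorphism groups

For $m\ge2$, consider the following statement.

> $(H_m)$: The group $\pi_j(\mathcal M(Z))$ is finitely generated for all admissible $Z$ and all $2\le j<m$, and $\pi_j(\mathrm{Top}(4))$ is finitely generated for all $j\le m+2$.

Throughout this subsection we assume $(H_m)$ and write $A(Z)=\pi_m(\mathcal M(Z))$. Then $H_j(BG_Z)$ is finitely generated for $j<m$, and $A(Z)\to H_m(BG_Z)$ is an almost isomorphism. Proposition 2.9 and the Serre spectral sequence give the following for each stratum $S$.

- (S1) $H_j(S/\!/G_X;\mathbb Z^w)$ is finitely generated for $j<m$.
- (S2) There are finitely many $F\in S$ such that $\bigoplus_F A(Z_F)\to H_m(S/\!/G_X)$ is almost onto.

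We produce families in $\mathcal W$ by Lashof's method of pulling back smooth structures along immersions [La]. Let $X^+$ be $X$ with an open outer collar, smoothed so that $e$ is smooth near $D$. Consider pairs $(\iota,F)$ with the following properties:

- $\iota:X^+\to X^+$ is a topological immersion equal to the identity near $\gamma$;
- $F$ is an immersed disk such that $\iota F$ is a smooth immersion.

Let $\mathcal P$ be the component of $(\mathrm{id},e)$ in the space of such pairs. The group $G_X$ acts by $h(\iota,F)=(\iota h^{-1},hF)$, and the forgetful map $\mathcal P\to\mathcal W$ is equivariant.

**Lemma 3.3.** *The group $\pi_j(\mathcal P)$ is polycyclic for $1\le j\le m$.*

*Proof.* Consider triples consisting of $\iota$, a map $f:D\to X$, and a trivialization of $(\iota f)^*TX^+$, all standard near the boundary. By the parametric $C^0$-dense Smale–Hirsch theorem [EM], a family of maps $\iota f$ can be moved to smooth framed immersions by an arbitrarily small homotopy. This can be done relative to a subfamily where they are already such. A small homotopy lifts through $\iota$, and the lifts have smooth transitions. So $\mathcal P$ is equivalent to a component of the space of triples.

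The pair $(X,\gamma)$ is equivalent to a finite relative CW complex with only 2-cells. By Theorem 2.4, $\pi_j(\mathcal P)$ is therefore an iterated extension of finitely many subquotients of $\pi_{j+2}(X)$, $\pi_{j+2}(\mathrm{Top}(4))$ and $\pi_{j+2}(O(4))$. ∎

**Proposition 3.4.** *For all large $N$, the map $A(X_N)\to A(X)$ is almost onto.*

*Proof.* By Lemma 3.3, the map $\pi_m(\mathcal P/\!/G_X)\to A(X)$ is almost onto. Put $N_0=N(m+1)$. By Theorem 3.1 the same is true of $\pi_m(\mathcal W_{N_0}/\!/G_X)\to A(X)$. Hence $H_m(\mathcal W_{N_0}/\!/G_X)\to H_m(BG_X)$ is almost onto.

By Proposition 2.8 and (S1), the finitely many strata of positive codimension contribute only a finitely generated group to $H_m$. By (S2), there are then finitely many $F$ lying in chambers such that $\bigoplus A(Z_F)\to A(X)$ is almost onto.

Kinks can be added inside the neighborhood of $f(D)$. So by Lemma 3.2, each of these $Z_F$ can be isotoped into $X_N$ when $N$ is large. ∎

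We now iterate. Let $X$ contain finitely many disjoint handles whose joint exterior $X_0$ is simply-connected. A neighborhood of $D_N$ is a kinky handle, and attaching 2-handles along its $2N$ tips recovers an ordinary 2-handle [Ca, Fr]. So if we pass to $X_N$ for one of the handles, then $X_N$ contains $2N$ new handles. Together with the remaining old ones, they have exterior $X_0$.

Treat each handle in turn, old or new, choosing each $N$ as large as we wish. This gives admissible manifolds
$$X=X^0\supset X^1\supset X^2\supset\cdots \tag{3.1}$$
whose complements build a Casson handle inside each original handle.

By Theorem 2.1(1), these Casson handles contain disks with the original framed boundaries. The disks are compact, so their exterior $X^\flat$ contains some $X^j$. Their meridians can be taken in $\partial X$, and they are null-homotopic in $X^j$. Hence $X^\flat$ is admissible. It has the same boundary and the same second Betti number as $X_0$.

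If $X$ is a 2-handlebody and we start from all its cocores, then every $X^i$ is a 2-handlebody, the handles used are cocores, and $X^\flat\cong D^4$.

**Lemma 3.5.**

1. *If $Z$ is a 2-handlebody, then $A(Z)$ is finitely generated, and $A(C)\to A(C\natural Z)$ is almost onto for every admissible $C$.*
2. *Every admissible $X$ contains a contractible admissible $C$ such that $A(C)\to A(X)$ is almost onto.*

*Proof.* By Proposition 3.4, we can choose (3.1) so that every $A(X^{i+1})\to A(X^i)$ is almost onto. Then $A(X^\flat)\to A(X)$ is almost onto. Apply this to the cocores of $Z$, first in $Z$ and then in $C\natural Z$. Since $A(D^4)=0$ by the Alexander trick, this proves (1).

For (2) we use induction on $b_2(X)$. It suffices to find one handle with simply-connected exterior when $b_2(X)>0$. Represent a primitive class of $H_2(X,\partial X)$ by a generically immersed disk whose double points cancel algebraically. If its Kervaire–Milnor invariant in $\mathbb Z/2$ vanishes, then it is homotopic to an embedded disk with a geometrically dual sphere [KPRT]. Otherwise, first take its boundary sum with an immersed disk in $D^4$ bounded by a knot of Arf invariant one. This makes the invariant vanish. ∎

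It remains to treat contractible manifolds. For this we need a statement about kernels.

**Proposition 3.6.** *Let $C$ be contractible and admissible. Let $X$ be a 2-handlebody, and let $e$ be a neighborhood of one of its cocores. For all large $N$ the following holds: if $A(C)\to A(C\natural X_N)$ is almost injective, then so is $A(C)\to A(C\natural X)$.*

*Proof.* Form $X'=C\natural X$ away from $e$. We use primes for the spaces associated with $X'$, and put $G'=G_{X'}$. By Theorem 2.3, $\mathrm{Homeo}(C,\partial)$ is connected, so it lies in $G'$. It fixes $e$, which gives a map $\beta:\mathcal M(C)\to\mathcal W'/\!/G'$. Let $\Lambda$ be the kernel of $A(C)\to A(X')$.

Consider the pairs $(\iota,e)\in\mathcal P'$ with $\iota$ equal to the identity near $X$. They form a space which is invariant under $\mathrm{Homeo}(C,\partial)$, and which is contractible by Theorem 2.4. So $\beta$ lifts to $\mathcal P'/\!/G'$. This lift sends $\Lambda$ into the image of $\pi_m(\mathcal P')$, which is finitely generated by Lemma 3.3.

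Put $N_0=N(m+1)$. By Theorem 3.1, $\Lambda$ has finitely generated image in $H_m(\mathcal W'_{N_0}/\!/G')$. By Proposition 2.8 and (S1), the strata of codimension at least two contribute only finitely generated relative homology in degree $m+1$. So $\Lambda$ has finitely generated image in $H_m(\mathcal W'^{\,1}_{N_0}/\!/G')$.

Let $\mathcal U'\subset\mathcal W'^{\,1}_N$ be the union of the standard chambers and of the walls whose lower side is standard. It is open, by Lemma 3.2 and because nearby disks in these strata have isotopic images [EK].

The space $\mathcal W'_{N_0}$ has finitely many chambers. So for large $N$, adding $N-N_0$ pairs of kinks in an outer collar near $\gamma$ defines an equivariant map $\mathcal W'^{\,1}_{N_0}\to\mathcal U'$. Hence
$$\Lambda\text{ has finitely generated image in }H_m(\mathcal U'/\!/G'). \tag{3.2}$$

Let $\mathcal U\subset\mathcal W$ be the preimage of $\mathcal U'$. The map in (3.2) factors as
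$$A(C)\to H_m(\mathcal M(C)\times\mathcal U/\!/G_X)\to H_m(\mathcal U'/\!/G'). \tag{3.3}$$
The first arrow is almost injective. So it suffices to show that the second is an almost isomorphism.

Let $S\subset\mathcal U$ and $S'\subset\mathcal U'$ be corresponding strata. We compare the fibers over $R$ described in Proposition 2.9. Every disk in $\mathcal U'$ can be isotoped into $X$. Since $C$ embeds in $D^4$, there is also an embedding $X'\to X$ whose restriction to $X$ is isotopic to the identity, relative to a neighborhood of $\gamma$. So the two fibers have the same components. They also have the same fundamental groups, because $C$ does not change intersection forms. Hence $B_S\to B_{S'}$ is an equivalence.

Over this common base, the map $\mathcal M(C)\times S/\!/G_X\to S'/\!/G'$ is given on fibers by
$$\mathcal M(C)\times BG_Z\to BG_{C\natural Z}.$$
Here $Z$ is $X_j$ or $X_j\natural(S^2\times D^2)$ with $j\le N$. In both cases $Z$ is a 2-handlebody which embeds in $X_N$. By Lemma 3.5(1) and the hypothesis, this map is an almost isomorphism on $\pi_m$, and hence on $H_m$. The lower homology groups are finitely generated. By the Serre spectral sequence, each stratum therefore gives an almost isomorphism on $H_m$.

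Walls are co-oriented by their lower sides. So Proposition 2.8 gives natural exact sequences
$$H_m(\text{walls})\to H_m(\text{chambers})\to H_m(\text{union})\to H_{m-1}(\text{walls})$$
for both spaces in (3.3). The last terms are finitely generated, and the five lemma completes the proof. ∎

**Proposition 3.7.** *If $(H_m)$ holds, then $\pi_m(\mathcal M(X))$ is finitely generated for every admissible $X$.*

*Proof.* By Lemma 3.5(2), it suffices to treat a contractible manifold $C$. Since $C$ embeds in $D^4$, the map $A(C)\to A(C\natural C)$ is split injective. So we may assume that $C$ has vanishing Kirby–Siebenmann invariant.

Let $Z$ be a 2-handlebody. Form (3.1) for $Z$, choosing each $N$ according to Proposition 3.6. Some $Z^j$ lies in $Z^\flat\cong D^4$, so $A(C)\to A(C\natural Z^j)$ is injective. By downward induction on $j$, the map $A(C)\to A(C\natural Z)$ is almost injective.

The homology sphere $\partial C$ bounds a 2-handlebody $Z'$. After blowing up, we may assume that its form is odd and indefinite, and hence diagonal. Let $Z$ be the punctured connected sum of copies of $\pm\mathbb{CP}^2$ with the same form. Then $C\natural Z\cong Z'$ by Theorem 2.2. So $A(C\natural Z)$ is finitely generated by Lemma 3.5(1), and therefore so is $A(C)$. ∎

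### 3.3. The inductive step for Top(4)

We continue to assume $(H_m)$, so Proposition 3.7 applies. Let $W_g$ be the punctured connected sum of $g$ copies of $S^2\times S^2$.

**Lemma 3.8.** *The group $\operatorname{colim}_gH_m(\mathcal M(W_g))$ is finitely generated.*

*Proof.* Regard $W_g$ as $D^4$ with $g$ pairs of 2-handles attached along Hopf links. For $J\subset[g]=\{1,\dots,g\}$, let $W_J$ be the corresponding sub-handlebody, and put $V_q(J)=H_q(BG_{W_J})$. For $q\le m$ these groups are finitely generated. By Theorems 2.2 and 2.3, they are functorial for isometric embeddings of hyperbolic forms. In particular $V_q$ is an FI-module, that is, a functor on finite sets and injections.

For $\emptyset\ne I\subset[g]$, consider embeddings in $W_g$ of the thickened cocores of the pairs in $I$. Let $E_I$ be the space of those which are standard on the boundary, represent the standard homology classes, and have simply-connected exterior. By Theorems 2.2 and 2.3, $G_{W_g}$ acts transitively on $E_I$, and
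$$E_I/\!/G_{W_g}\simeq BG_{W_{[g]\setminus I}}.$$

Apply Proposition 2.6 with the $g$ pairs of belt circles as colors. Here $C_\gamma$ consists of the class of the cocore, and $s_\gamma$ is the sphere given by the same 2-handle. Let $g\ge n(m)$, and take a $G_{W_g}$-bundle over a compact polyhedron of dimension at most $m$. Apply Lemma 2.5 to local families of such embeddings. The functions (2.1) lift the classifying map to $\operatorname{hocolim}_IE_I/\!/G_{W_g}$. So this homotopy colimit surjects onto $H_q(BG_{W_g})$ for $q\le m$.

We now use an argument of [CEFN]. The spectral sequence of the homotopy colimit has
$$E^1_{p,q}=\bigoplus_{|I|=p+1}V_q([g]\setminus I).$$
If $V_q$ is a finitely generated FI-module, then for each $p\ge1$ we have $E^2_{p,q}=0$ when $g$ is large [CEFN, Theorem A and §2.4]. By induction on $q\le m$, it follows that $\bigoplus_iV_q([g]\setminus\{i\})\to V_q([g])$ is onto for large $g$, and hence that $V_q$ is finitely generated.

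A finitely generated FI-module has finite degree [RW, §4.4]. So the groups $H_p(O_{g,g}(\mathbb Z);V_q([g]))$ stabilize as $g\to\infty$ [RW, Theorem A and §5.4]. Each of them is finitely generated by [BS]. The Serre spectral sequence of
$$BG_{W_g}\to\mathcal M(W_g)\to BO_{g,g}(\mathbb Z)$$
completes the proof. ∎

We need the following theorem of Galatius and Randal-Williams [GR17, Theorem 1.5]. Let $Y$ be a closed spin 3-manifold. Take the moduli space of smooth simply-connected spin cobordisms from $Y$ to $S^3$, and form its mapping telescope under gluing $(S^3\times I)\#(S^2\times S^2)$ at $S^3$. This telescope maps by a homology equivalence to a space of paths in the classifying space of the spin cobordism category. That path space is equivalent to $\Omega^\infty MT\mathrm{Spin}(4)$, whose components have finitely generated homology groups. Gluing a cobordism at $Y$ corresponds to concatenation with a path.

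**Proposition 3.9.** *If $(H_m)$ holds, then $\Pi=\pi_{m+3}(\mathrm{Top}(4))$ is finitely generated.*

*Proof.* Let $E\to\mathcal M(W_g)$ be the universal bundle. The fiberwise fundamental class and the vertical tangent microbundle give homomorphisms
$$\kappa:H_m(\mathcal M(W_g))\to H_{m+4}(E,\partial E)\to H_{m+4}(B\mathrm{STop}(4),BSO(4)).$$
They are compatible with increasing $g$, because the added piece is smooth. By Lemma 3.8, their total image is finitely generated.

By $(H_m)$, the Hurewicz map
$$h:\Pi=\pi_{m+4}(B\mathrm{STop}(4))\to H_{m+4}(B\mathrm{STop}(4),BSO(4))$$
is almost injective. So it suffices to show that the image of $\kappa$ contains $h(\Pi_0)$ for some subgroup $\Pi_0$ with $\Pi/\Pi_0$ finitely generated.

Let $K=\bigvee_{x\in\Pi}S^m_x$. Choose a map $K\times(\mathbb R^4\setminus0)\to\mathrm{Top}(4)$ which is trivial over the base point and on a cone around a ray, and which represents $x$ on $S_x^m\wedge S^3$. By Theorem 2.4, it is homotopic to the differential of a family of topological immersions $\iota_b:\mathbb R^4\setminus0\to\mathbb R^4$. We may take these standard at the base point and on a smaller cone.

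Let $U$ be obtained from $\mathbb R^4$ by connected sum with $S^2\times S^2$ at a sequence of points tending to infinity along the ray. Pulling back by $\iota_b$ gives a family of smooth spin structures $U_b$ on $U\setminus0$.

A *cut* of $U_b$ is a closed connected smooth hypersurface which separates $0$ from infinity and whose unbounded side is simply-connected. We claim that cuts exist outside every compact set. Start with any connected separating smooth hypersurface outside a large round sphere. Its unbounded side has finitely generated fundamental group, which we kill by spin surgeries on circles. These circles are null-homotopic outside the round sphere. So the surgeries only add finitely many summands $S^2\times S^2$ there, and these are absorbed by shifting the summands along the ray. This proves the claim.

A cut extends to a family of cuts for nearby $b$. Consider pairs $(O,Y)$, where $O\subset K$ is open and contractible and $Y$ is a family of cuts over $O$. Put $(O,Y)<(O',Y')$ if $O\subset O'$ and $Y_b$ lies outside $Y'_b$ for all $b\in O$. For each $b$, the pairs with $b\in O$ form a downward directed set. So $\operatorname{hocolim}O\to K$ is a weak equivalence [Lu, Theorem A.3.1].

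Let $\mathcal N(O,Y)$ be the bundle over $O$ whose fiber at $b$ is the telescope associated above with $Y_b$. For $(O,Y)<(O',Y')$, glue on the region between $Y'_b$ and $Y_b$. This preserves simple connectivity, since the new fundamental group is a quotient of that of the unbounded side of $Y'_b$. So $\mathcal N$ is a functor, and by the quoted theorem it takes every morphism to a homology equivalence.

The map $p:\operatorname{hocolim}\mathcal N\to K$ therefore has a spectral sequence with
$$E^2=H_*\big(K;H_*(\Omega^\infty MT\mathrm{Spin}(4))\big).$$
Since $K$ is a wedge of $m$-spheres, $p_*:H_m(\mathcal R)\to H_m(K)$ is almost onto for each component $\mathcal R$ of $\operatorname{hocolim}\mathcal N$.

Given a cobordism from $Y_b$ to $S^3$, glue it to the compact side of $Y_b$ in $U$, including the point $0$. The result is a simply-connected topological spin 4-manifold with boundary $S^3$. It is unchanged by the morphisms of our poset. Choose $\mathcal R$ so that its signature is zero. By Theorem 2.2, we obtain a map $\mathcal R\to\operatorname{hocolim}_g\mathcal M(W_g)$.

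The corresponding bundles are fiberwise smooth away from the section $0$. Near that section they are pulled back along $p$ from $K\times\mathbb R^4$, with the framings $d\iota_b$ off the origin. By excision, for $z\in H_m(\mathcal R)$ the class $\kappa(z)$ is the image of $p_*z\times[D^4,S^3]$. This is $\pm h(x)$, where $x$ is the image of $p_*z$ under the surjection $H_m(K)\to\Pi$ sending $[S^m_x]$ to $x$. We may therefore take $\Pi_0$ to be the image of $H_m(\mathcal R)$. ∎

### 3.4. Proof of Theorems 1.1 and 1.2

The map $\mathrm{Top}(4)/O(4)\to\mathrm{Top}/O$ is 5-connected [FQ, 8.7A; GGHKP], so $(H_2)$ holds. By Propositions 3.7 and 3.9, $(H_m)$ implies $(H_{m+1})$. This proves Theorem 1.2. Together with Theorem 2.3, it also proves Theorem 1.1 when $\partial X\ne\emptyset$.

Let $X$ be closed. Then $\pi_0(\mathrm{Homeo}(X))$ contains the isometry group of the intersection form with index at most two [Fr, Pe, Qu]. For the higher groups, use the fibration
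$$\mathrm{Homeo}(X\setminus\operatorname{int}D^4,\partial)\to\mathrm{Homeo}(X)\to\mathrm{Emb}(D^4,X).$$
By Kister's theorem [Ki], its base is equivalent to a principal $\mathrm{Top}(4)$-bundle over $X$. So the base and the fiber both have finitely generated abelian homotopy groups in positive degrees. This proves Theorem 1.1 for closed $X$. ∎

## 4. Applications

### 4.1. Moduli spaces and characteristic classes

*Proof of Corollary 1.3.* A simply-connected space with finitely generated homotopy groups is of finite type. This applies to the universal covers of $B\mathrm{Homeo}(X,\partial)$ and $B\mathrm{Top}(4)$. The fundamental groups of these spaces are arithmetic up to finite index, so their classifying spaces are of finite type too. This proves the first two assertions.

The fiber of $\mathcal M^{fs}(X)\to B\mathrm{Homeo}(X)$ is a union of components of a space of sections over $X$ with fiber $\mathrm{Top}(4)/O(4)$. The latter space is 2-connected, with $\pi_3=\mathbb Z/2$ and $\pi_4=0$. So the section space has finitely many components. Their homotopy groups are polycyclic by Theorem 1.2. Hence the fiber, and therefore $\mathcal M^{fs}(X)$, is of finite type. ∎

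*Proof of Corollary 1.5.* Galatius and Randal-Williams [GR23] proved algebraic independence in $H^*(B\mathrm{Top}(4);\mathbb Z)\otimes\mathbb Q$. The statement with rational coefficients is recorded as unknown in [LX]. By Corollary 1.3, the two rings coincide. ∎

### 4.2. Comparison between Diff and Homeo

*Proof of Corollary 1.4.* The targets are finitely generated abelian groups, by Theorem 1.1 and Corollary 1.3. So are all their subgroups. ∎

To show that a smooth family is exotic, one has usually had to construct a topological trivialization of it. For infinite collections of families, Corollary 1.4 makes this step unnecessary. If some gauge-theoretic homomorphism on $\pi_k(\mathrm{Diff}(X,\partial))$, with $k\ge1$, has image of infinite rank, then so does its restriction to the topologically trivial classes.

## 5. Appendix

### 5.1. Proof of Lemma 2.5

For $0\le j\le d$ we construct finitely many closed sets $K^j_a$ whose interiors cover $K$, and compact polyhedra $L^j_a$ with $L^j_a\subset P_b$ for all $b\in K^j_a$. For $j=0$, take the $L_a^0$ to be points.

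Given stage $j<d$, let $L^j(b)$ be the union of those $L^j_a$ with $b\in K^j_a$. For each $b$, choose a compact polyhedron $L\subset P_b$ containing $L^j(b)$ in which every map $S^j\to L^j(b)$ is null-homotopic. On a closed neighborhood of $b$ we have $L^j(b')\subset L^j(b)$ and $L\subset P_{b'}$. Finitely many such neighborhoods, with their polyhedra $L$, form stage $j+1$.

Triangulate $K$ more finely than all these covers. Define $s$ by induction over the skeleta, sending each $j$-simplex into some $L^j_a$ such that $K^j_a$ contains that simplex. The choice of the polyhedra $L$ allows each extension. ∎

### 5.2. Proof of Proposition 2.8

We first give the metrizable model of $\mathcal W$. Let $B_\epsilon\subset\mathbb R^2$ be the closed disk of radius $\epsilon$. Consider triples $(\epsilon,F,u)$, with $\epsilon>0$ small, such that:

- $F:D\times B_\epsilon\to X$ is continuous, with $F^{-1}(\partial X)=\partial D\times B_\epsilon$;
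- $F=e$ on the closed $\epsilon$-neighborhood of $\partial D\times B_\epsilon$, and this neighborhood contains no marked point;
- $u:X\to\ell^2$ is continuous, and $uF$ is a smooth immersion.

After rescaling $B_\epsilon$, give $F$ and $u$ the $C^0$-topology and $uF$ the $C^\infty$-topology. The resulting space is metrizable, and $G_X$ acts by $(\epsilon,hF,uh^{-1})$. The transitions of $F$ are transitions of $uF$, so they are smooth and vary continuously.

Conversely, a compact family of germs admits such $\epsilon$ and $u$. Take for $u$ the direct sum of the maps $(\chi_a,\chi_aF_a^{-1})$, where the $F_a$ are finitely many injective restrictions of $F$ and the $\chi_a$ are smooth bump functions. Two choices are joined by shrinking $\epsilon$ and using $(u\cos t,u'\sin t)$ in $\ell^2\oplus\ell^2\cong\ell^2$. So forgetting $\epsilon$ and $u$ is a weak equivalence on every subset defined by a condition on the germ.

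Let $F_0\in S$ have ordered marked points $x^0=(x_1^0,\dots,x_n^0)$. Single out one point in each class of the partition. For $(F,x)$ near $(F_0,x^0)$ in $\mathcal W\times D^n$, the transitions from neighborhoods of the other points to neighborhoods of the chosen ones are still defined. Let $\Psi(F,x)$ consist of $x$ and the jets of these transitions at the $x_i$.

The map $\Psi$ takes values in a jet manifold, in which the records of $S$ form a submanifold $\tilde R$, say of codimension $p$. Put $\tilde S=\Psi^{-1}(\tilde R)$ and $q=p-2n$. A point with $r$ preimages contributes at least $4(r-1)-2r$ to $q$. A double point contributes $0$ if its multiplicity is one, $1$ if it is two, and at least $2$ otherwise. This gives the stated codimensions.

Choose a $p$-parameter family $\phi_v$ of diffeomorphisms of $H$, supported near the $x_i^0$, such that $v\mapsto\Psi(F_0\phi_v,x^0)$ is transverse to $\tilde R$. By the inverse function theorem with continuous parameters, the map
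$$\tilde S\times\mathbb R^p\to\mathcal W\times D^n,\qquad(F,x,v)\mapsto(F\phi_v^{-1},x)$$
is a local homeomorphism at $(F_0,x^0,0)$.

By semicontinuity of multiplicities, $\tilde S$ is locally the graph of a continuous map $S\to\mathbb R^{2n}$. Extend this map by Tietze's theorem and subtract it. This shows that $S\times0$ is locally flat of codimension $p$ in $\mathcal O\times\mathbb R^{2n}$.

A closed locally flat subset of a metrizable space has a Thom isomorphism, by the usual Mayer–Vietoris argument. Removing the factor $\mathbb R^{2n}$ by the suspension isomorphism gives the proposition. For homotopy quotients, choose a metrizable model of $BG_X$. The homotopy quotient is then a metrizable fiber bundle over it, and the same argument applies. ∎
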